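\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Down}{\operatorname{Down}}

\title{Exact colorings of trees and graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $4$-regular tree has an fiid proper $3$-coloring, so the Bernoulli shift of $F_2$ has measurable chromatic number $3$. We also show that every graph of maximum degree $4$ and large enough girth is $3$-colorable, measurably so if the graph is Borel. The same holds for degree $6$ with $4$ colors, which determines the measurable chromatic number of $F_3$, and for degree $9$ with $5$ colors.
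\end{abstract}

\maketitle

\section{Introduction}

This paper determines the measurable chromatic number of the Bernoulli shift of $F_2$ (see \cite{KM} for the background to this problem). The measurable Brooks theorem of Conley, Marks and Tucker-Drob \cite{CMT} shows that four colors are enough. Thornton \cite{Th} showed that the fourth color can be made arbitrarily rare, and found a $5$-coloring for $F_3$ whose fifth color is arbitrarily rare. We remove the rare color in both cases.

\begin{thm}\label{thm:main}
The tree $T_4$ has an $\aut(T_4)$-fiid $3$-coloring, and $T_6$ has an $\aut(T_6)$-fiid $4$-coloring. The Bernoulli shifts of $F_2$ and $F_3$ have measurable chromatic numbers exactly $3$ and $4$.
\end{thm}

It turns out that neither the iid labels nor the absence of cycles is needed.

\begin{thm}\label{thm:general}
Suppose that $(d,q)$ is one of $(4,3)$, $(6,4)$, $(9,5)$, or that $d,q\geq 3$ and
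\[d\leq 1+q\Bigl(\frac12+\frac13+\dots+\frac1q\Bigr).\]
Then there is a constant $g_0$ for which the following hold.
\begin{enumerate}
\item $T_d$ has an $\aut(T_d)$-fiid $q$-coloring.
\item Every graph of maximum degree at most $d$ and girth at least $g_0$ is $q$-colorable.
\item Every Borel graph of maximum degree at most $d$ and girth at least $g_0$ has a $\mu$-measurable $q$-coloring, for every Borel probability measure $\mu$ on its vertices.
\item There is a randomized $\mathsf{LOCAL}$ algorithm that $q$-colors $n$-vertex forests of maximum degree at most $d$ in $o(\log n)$ rounds.
\end{enumerate}
\end{thm}

Parts (1) and (3) answer the first two problems at the end of \cite{Th}. The third asks for a sublogarithmic uniform algorithm that $5$-colors $T_6$. It is answered by (4), given the correspondence between randomized and uniform algorithms in \cite{BCG}. In (3) one cannot ask for a Borel coloring, by a theorem of Marks \cite{Ma}.

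Part (2) bears on Gr\"unbaum's conjecture \cite{Gr} that there are $k$-regular $k$-chromatic graphs of arbitrarily large girth. Kostochka's bound $\lfloor d/2\rfloor+2$ for graphs of large girth \cite{Ko} refutes the conjecture for $k\geq5$. Part (2) refutes it for $k=4$, which to our knowledge was the remaining case. It also lowers Kostochka's bound by one for $d=6$, where four colors are necessary \cite{Ta}, and for $d=9$. For large $d$ the theorem uses $(1+o(1))d/\ln d$ colors. That asymptotic bound was already known \cite{Kim,Ber}, and it is optimal for fiid colorings \cite{RV}. For three colors the only degree we leave undecided is $d=5$.

Our starting point is the greedy algorithm with forced moves that Achlioptas and Moore \cite{AM} and Shi and Wormald \cite{SW} analyzed on random graphs, and that Thornton adapted to trees. The three pairs listed in Theorem \ref{thm:general} match the bounds of Shi and Wormald for random regular graphs. The proofs below do not depend on those analyses, and every computation can be checked by hand.

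\subsection{Notation and conventions}

Throughout, $d,q\geq 3$ and $b=d-1$. The set of colors is $[q]=\{0,\dots,q-1\}$, and all colorings, total or partial, are proper. We write $u\sim v$ for adjacency. Paths do not repeat vertices, and the \textbf{inner} vertices of a path are those other than its two ends.

For neighbors $x,y$ in the $d$-regular tree $T_d$, the \textbf{branch} $\br_x(y)$ is the component of $y$ in $T_d\sm\{x\}$. The \textbf{depth} of a vertex in this branch is its distance from $x$, so $y$ has depth $1$. We use the same words in a graph of large girth, at depths where it looks like a tree.

A $\Gamma$-fiid coloring of $T_d$ is a $\Gamma$-equivariant measurable function of iid uniform $[0,1]$ vertex labels that is almost surely a coloring. In an $r$-round randomized $\mathsf{LOCAL}$ algorithm on an $n$-vertex graph, each vertex computes its output from $n$ and its ball of radius $r$, which carries iid labels. The algorithm must succeed with probability at least $1-1/n$.

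\subsection{A note about measurable colorings}

View $T_{2r}$ as the Cayley graph of $F_r=\langle s_1,\dots,s_r\rangle$. Measurable colorings of the Bernoulli shift $[0,1]^{F_r}$ are then the same as $F_r$-fiid colorings of $T_{2r}$, and every $\aut(T_{2r})$-fiid coloring is one of these. We use two results from this setting.

\begin{thm}[Bowen \cite{Bow}; see also \cite{BGH}]\label{thm:entropy}
If $(X_v)_{v\in F_r}$ is an $F_r$-fiid process with finitely many values, then its Shannon entropies satisfy
\[\sum_{i=1}^r H(X_e,X_{s_i})\geq (2r-1)H(X_e).\]
\end{thm}

\begin{thm}[Bernshteyn \cite{Ber}]\label{thm:lll}
Let $V$ be a standard Borel space and $Q$ a finite set. Consider a Borel family of constraints on functions $V\to Q$, each involving boundedly many points of $V$. Suppose that a uniformly random function violates each constraint with probability at most $p$, and that each constraint shares points with at most $\Delta$ others. If $p(\Delta+1)^8\leq 2^{-15}$, then for every Borel probability measure $\mu$ on $V$ some $\mu$-measurable function satisfies the constraints.
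\end{thm}

\section{Exact colorings}

In this section we prove Theorem \ref{thm:main} and part (1) of Theorem \ref{thm:general}.

\subsection{Overview}

Give each vertex an alarm clock. An uncolored vertex takes a random available color when its alarm rings. It also takes a color at once if only one remains available, and this may force its neighbors in turn. In discrete time these cascades of forced moves sometimes collide, which is the source of the rare color in \cite{Th}. In continuous time they should never collide, but it is no longer clear that the algorithm defines anything on an infinite tree.

We make sense of it through messages. The message from $u$ to $v$ says when, and with which color, $u$ would be colored if $v$ were absent. Messages satisfy a recursion, and we choose the law of the alarms so that the uniform distribution is a fixed point. No differential equation then has to be solved. It remains to show that the messages are determined by the iid labels, the property that Aldous and Bandyopadhyay \cite{AB} call endogeny. This follows from one estimate, Lemma \ref{lem:path}, which limits how far any influence can travel along a path. The same estimate drives Section \ref{sec:repair}.

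\subsection{Definitions and some lemmas}

We begin with the deterministic rule.

\begin{dfn}
A \textbf{message} is a pair $(t,a)\in[0,1]\times[q]$, consisting of a time and a color. A \textbf{seed} is a pair $\omega=(\alpha,\pi)$, where $\alpha\in[0,1]$ is the alarm time and $\pi$ is an ordering of $[q]$.

For a finite list $L$ of messages, let $A_L(t)$ be the set of colors not carried by any message of $L$ with time at most $t$. Let $t^*$ be the least $t$ such that $t=\alpha$ or $|A_L(t)|\leq1$. Let $a^*$ be the $\pi$-first element of $A_L(t^*)$, or of $[q]$ if $A_L(t^*)$ is empty. Define
\[F(\omega,L)=(t^*,a^*).\]
\end{dfn}

Two properties are immediate from the definition.
\begin{enumerate}
\item[(F1)] If $L$ and $L'$ contain the same messages of time less than $s$, and $F(\omega,L)$ has time less than $s$, then $F(\omega,L')=F(\omega,L)$.
\item[(F2)] The messages of $L$ with time less than $t^*$ carry at most $q-2$ colors. Either $t^*=\alpha$, or some message of $L$ has time $t^*$.
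\end{enumerate}

\begin{dfn}
A \textbf{configuration} on a $d$-regular graph assigns a seed $\omega_v$ to each vertex and a message $m(u\to v)$ to each directed edge. The time and color of a vertex $v$ are
\[\bigl(t(v),c(v)\bigr)=F\bigl(\omega_v,(m(w\to v))_{w\sim v}\bigr).\]
The vertex $v$ is \textbf{sound} if its $d$ incoming messages have distinct times and, for every $u\sim v$, the messages $m(u\to v)$ and $m(v\to u)$ have distinct times and
\[m(v\to u)=F\bigl(\omega_v,(m(w\to v))_{w\sim v,\,w\neq u}\bigr).\]
We write $u\Rightarrow v$ if $m(u\to v)$ is earlier than $m(v\to u)$. A path is \textbf{rising} if $t$ is nondecreasing along it.
\end{dfn}

\begin{lem}\label{lem:sound}
Let $u$ and $v$ be sound neighbors.
\begin{enumerate}
\item If $u\Rightarrow v$, then $(t(u),c(u))=m(u\to v)$, $t(u)\leq t(v)$, and $c(u)\neq c(v)$.
\item The message $m(u\to v)$ has time at most $t(v)$ if and only if $u\Rightarrow v$.
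\item The sound neighbors $w$ of $v$ with $t(w)<t(v)$ use at most $q-2$ colors.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The message $m(u\to v)$ is computed from all inputs to $u$ except $m(v\to u)$, and it is earlier than that input. By (F1), it equals $(t(u),c(u))$. If $t(v)<t(u)$, then (F1) gives $m(v\to u)=(t(v),c(v))$, contradicting $u\Rightarrow v$. So $t(u)\leq t(v)$, and $c(u)$ is unavailable to $v$ at time $t(v)$. At most one message reaches $v$ at exactly that time, so by (F2) some color is still available. Hence $c(v)\neq c(u)$.

(2) If $u\Rightarrow v$, use (1). Otherwise $v\Rightarrow u$, so $m(u\to v)$ is later than $m(v\to u)$, whose time is $t(v)$.

(3) By (1), each such $w$ has $w\Rightarrow v$ and $m(w\to v)=(t(w),c(w))$. Now apply (F2).
\end{proof}

Next we introduce randomness. A \textbf{random message} is uniformly distributed on $[0,1]\times[q]$.

\begin{dfn}
Let $Y(t)$ be the probability that $|A_L(t)|\geq2$, where $L$ consists of $b$ independent random messages. This is a polynomial, positive on $[0,1]$, with $Y(0)=1$. Put
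\[g(t)=-\frac{(1-t)Y'(t)}{Y(t)}.\]
The pair $(d,q)$ is \textbf{subcritical} if $\gamma:=\max_{[0,1]}g<1$.
\end{dfn}

We will see that $g(t)$ is the growth rate of cascades at time $t$. Proposition \ref{prop:comp} shows that the pairs in Theorem \ref{thm:general} are subcritical. Until then, and again in Section \ref{sec:repair}, we fix a subcritical pair.

The function $\varphi(t)=(1-t)/Y(t)$ has $\varphi(0)=1$, $\varphi(1)=0$ and $\varphi'=-(1-g)/Y<0$. So we may define a \textbf{random seed} by taking $\bb P(\alpha>t)=\varphi(t)$, with $\pi$ uniform and independent of $\alpha$. Note that $\alpha$ has a bounded density.

A \textbf{site} is a pair $\zeta=(\omega,L)$, where $\omega$ is a seed and $L$ is a list of $b-1$ messages. It records what an inner vertex of a path receives from off the path. In a \textbf{random site}, the seed and the messages are random and independent.

\begin{lem}\label{lem:fixed}
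\leavevmode
\begin{enumerate}
\item Applying $F$ to a random seed and $b$ random messages, all independent, gives a random message.
\item Fix $t$ and a color $a$. A random site satisfies $\alpha>t$, $|A_L(t)|=2$ and $a\in A_L(t)$ with probability $g(t)/b$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the output has time greater than $t$ with probability $\varphi(t)Y(t)=1-t$, and its law is invariant under permuting the colors.

For (2), let $Y_2(t)$ be the probability that $b-1$ random messages leave exactly two colors at time $t$. A list of $b$ messages drops to one available color at time $t$ when one message arrives at time $t$, the others leave exactly two colors, and the arriving message carries one of those two. Hence $-Y'=b\,(2/q)\,Y_2$. The probability in question is $\varphi\,(2/q)\,Y_2=-\varphi Y'/b=g/b$.
\end{proof}

We now fix some constants. Choose $\theta\in(\gamma,1)$ and divide $[0,1]$ into $N$ disjoint intervals of length $1/N$, called \textbf{cells}. A site is \textbf{busy} in a cell $I$ if its alarm time or one of its message times lies in $I$. For a random site this has probability at most some $\beta=O(1/N)$. By taking first $\lambda>1$ large and then $N$ large, we arrange that
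\begin{equation}\label{eq:constants}
\frac\gamma b+q\lambda\beta+\frac q\lambda<\frac\theta b.
\end{equation}

\begin{dfn}
A site \textbf{links} two distinct colors $a,a'$ in a cell $I$ if it is not busy in $I$, its alarm is later than $I$, and $A_L(t)=\{a,a'\}$ for $t\in I$.

A sequence of sites $\zeta_1,\dots,\zeta_k$ is \textbf{open} if there are cells $I_1\leq\dots\leq I_k$, colors $a_0,\dots,a_k$, and a marking of each index as \emph{link}, \emph{busy} or \emph{free}, such that:
\begin{itemize}
\item if $j$ is marked link, then $\zeta_j$ links $a_{j-1}$ and $a_j$ in $I_j$;
\item if $j$ is marked busy, then $\zeta_j$ is busy in $I_j$;
\item $\#\mathrm{free}\leq\#\mathrm{busy}+N$.
\end{itemize}
\end{dfn}

\begin{lem}[Path Lemma]\label{lem:path}
There is a constant $C$ such that a sequence of $k$ independent random sites is open with probability at most $C(\theta/b)^k$.
\end{lem}
\begin{proof}
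There are at most $(k+1)^N$ nondecreasing sequences of cells. Fix one, and take a union bound over colors and markings. Give each marking the weight $\lambda^{N+\#\mathrm{busy}-\#\mathrm{free}}$, which is at least $1$ for the permitted markings, and then sum over all markings. The sites are independent, so we can sum one index at a time. Given $a_{j-1}$, the sum over $a_j$ contributes at most $\gamma/b$ for the mark link, by Lemma \ref{lem:fixed}(2). It contributes at most $q\lambda\beta$ for the mark busy and $q/\lambda$ for the mark free. The total is at most
\[(k+1)^N q\lambda^N\Bigl(\frac\gamma b+q\lambda\beta+\frac q\lambda\Bigr)^k,\]
and the inequality \eqref{eq:constants} is strict.
\end{proof}

The Path Lemma is useful because both kinds of influence that concern us require open sequences. We need one observation to see this. Write $L+L'$ for the concatenation of two lists.

\begin{lem}\label{lem:link}
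Suppose that the site $\zeta=(\omega,L)$ is not busy in $I$, and that $F(\omega,L+L')=(t,a')$ with $t\in I$. Then $L'$ contains a message $(t,a)$ of time $t$. If no other message of $L'$ has time at most $t$, then $\zeta$ links $a$ and $a'$ in $I$.
\end{lem}
\begin{proof}
The first claim follows from (F2). Since $\alpha\geq t$ and $\alpha\notin I$, the alarm is later than $I$. The set $A_L$ is constant on $I$, and by (F2) it has at least two elements there. As $t\neq\alpha$, removing $a$ leaves at most one element. So $A_L(t)=\{a,a'\}$.
\end{proof}

To \textbf{feed} a message $m_0$ through sites $\zeta_j=(\omega_j,L_j)$, $1\leq j\leq k$, is to compute $m_j=F(\omega_j,L_j+(m_{j-1}))$ in turn. The result is $m_k$.

\begin{lem}\label{lem:feed}
If feeding two messages through $\zeta_1,\dots,\zeta_k$ gives different results, then this sequence is open.
\end{lem}
\begin{proof}
Call the two runs $(m_j)$ and $(m'_j)$. They differ at every index. Let $s_j$ be the smaller of the times of $m_j$ and $m_j'$, and let $I_j$ be the cell containing $s_j$. By (F1), $s_j<s_{j-1}$ would imply $m_j=m'_j$. So $I_0\leq I_1\leq\dots\leq I_k$.

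Working backwards, we pick $n_j\in\{m_j,m'_j\}$ with time in $I_j$, and we let $a_j$ be its color. Start with a message $n_k$ of time $s_k$, and suppose that $n_j$ has been picked. If $I_{j-1}\neq I_j$, mark $j$ free. If $I_{j-1}=I_j$ and $\zeta_j$ is busy in $I_j$, mark $j$ busy. In both cases pick $n_{j-1}$ with time $s_{j-1}$. In the remaining case mark $j$ link, and take $n_{j-1}$ from the same run as $n_j$. By Lemma \ref{lem:link}, $n_{j-1}$ has the same time as $n_j$, and $\zeta_j$ links $a_{j-1}$ and $a_j$ in $I_j$. Fewer than $N$ indices are free.
\end{proof}

In a configuration, the \textbf{sites along a path} $v_0,\dots,v_{k+1}$ are $\zeta_1,\dots,\zeta_k$, where $\zeta_j$ consists of $\omega_{v_j}$ and the messages to $v_j$ from its neighbors other than $v_{j-1}$ and $v_{j+1}$.

\begin{lem}\label{lem:rising}
The sites along a rising path of sound vertices form an open sequence.
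\end{lem}
\begin{proof}
Let $I_j$ be the cell containing $t(v_j)$, and let $a_j$ be the color of the earlier of the two messages on the edge $v_jv_{j+1}$. Orient the edges of the path by $\Rightarrow$. By Lemma \ref{lem:sound}(2), the messages along the path that reach $v_j$ by time $t(v_j)$ are exactly those on edges oriented toward $v_j$.

Mark $j$ free if both path edges point toward $v_j$. Otherwise, mark $j$ busy if $\zeta_j$ is busy in $I_j$, and link if it is not. If both edges point away from $v_j$, then $\zeta_j$ is busy in $I_j$ by Lemma \ref{lem:link}. Such an index lies between any two free indices, so $\#\mathrm{free}\leq\#\mathrm{busy}+1$.

If $j$ is marked link, then one edge points in and the other points out. By Lemma \ref{lem:link}, $\zeta_j$ links the color of the incoming message and $c(v_j)$. By Lemma \ref{lem:sound}(1), these two colors are $a_{j-1}$ and $a_j$ in some order.
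\end{proof}

\subsection{An exact coloring}

The \textbf{data} at a vertex $v$ consist of a seed $\omega_v$, a message $\sigma_v$, and a \textbf{priority} $\xi_v\in[0,1]$. Priorities are used only in Section \ref{sec:repair}. Given data on a $d$-regular graph, define the \textbf{stage $n$ configuration} $m_n$ by
\[m_0(u\to v)=\sigma_u,\qquad m_{n+1}(u\to v)=F\bigl(\omega_u,(m_n(w\to u))_{w\sim u,\,w\neq v}\bigr).\]
In \textbf{random data}, each $\omega_v$ is a random seed, each $\sigma_v$ is a random message, each $\xi_v$ is uniform, and all of these are independent. Such data can be read off from iid uniform labels.

\begin{thm}\label{thm:limit}
For random data on $T_d$, the following hold almost surely.
\begin{enumerate}
\item Each sequence $m_n(u\to v)$ is eventually constant. Its limit $m_\infty(u\to v)$ is a random message depending only on the data in $\br_v(u)$.
\item Every vertex is sound in $m_\infty$. Consequently $c$ is an $\aut(T_d)$-fiid $q$-coloring.
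\item In $m_\infty$, only finitely many rising paths start or end at any given vertex.
\end{enumerate}
\end{thm}
\begin{proof}
By induction and Lemma \ref{lem:fixed}(1), $m_n(u\to v)$ is a random message depending only on the data in $\br_v(u)$.

Consider the $b^n$ directed edges that lie $n$ steps behind $u\to v$. The messages $m_n(u\to v)$ and $m_{n+1}(u\to v)$ come from the same recursion of depth $n$, with inputs $m_0(e)$ and $m_1(e)$ respectively on these edges $e$. The pairs $(m_0(e),m_1(e))$ are independent of each other and of the seeds used in the recursion. Replace the inputs $m_0(e)$ by $m_1(e)$ one at a time. At each replacement, the other inputs are independent random messages. So by Lemma \ref{lem:fixed}(1), the $n$ sites between $e$ and $u\to v$ are independent random sites. By Lemma \ref{lem:feed}, the output changes only if they form an open sequence. Therefore
\[\bb P\bigl(m_{n+1}(u\to v)\neq m_n(u\to v)\bigr)\leq b^n\,C(\theta/b)^n=C\theta^n,\]
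and (1) follows from the Borel--Cantelli lemma.

The limit messages satisfy the recursion. Messages from disjoint branches are independent and have uniform times, so their times are almost surely distinct. Thus every vertex is sound, and $c$ is proper by Lemma \ref{lem:sound}(1). The construction commutes with all automorphisms, which proves (2).

The sites along any fixed path in $m_\infty$ are independent random sites. By Lemmas \ref{lem:path} and \ref{lem:rising}, a rising path with $k$ inner vertices starts or ends at a given vertex with probability at most $2db^k\,C(\theta/b)^k$. This tends to $0$, which proves (3).
\end{proof}

It remains to find subcritical pairs.

\begin{prop}\label{prop:comp}
Every pair $(d,q)$ in Theorem \ref{thm:general} is subcritical.
\end{prop}
\begin{proof}
Let $G_j$ be the probability that $j$ independent uniform colors miss at least two colors. Then $Y(t)=\sum_j\binom bj t^j(1-t)^{b-j}G_j$, and so
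\begin{equation}\label{eq:poly}
Y(t)+(1-t)Y'(t)=\sum_{j=0}^b\binom bj t^j(1-t)^{b-j}\bigl[G_j-(b-j)(G_j-G_{j+1})\bigr].
\end{equation}
We must show that this is positive on $[0,1]$. At $t=1$ it equals $G_b>0$, so assume $t<1$.

Let $x_j$ count the sequences in $[q]^j$ that miss at least two colors, and let $y_j$ count those that miss exactly two. Then $G_j=x_j/q^j$ and $G_j-G_{j+1}=(2/q)y_j/q^j$. With $\rho=t/(q(1-t))$, the sum \eqref{eq:poly} is $(1-t)^b$ times
\[P(\rho)=\sum_{j=0}^b\binom bj\Bigl[x_j-\frac{2(b-j)}q\,y_j\Bigr]\rho^j.\]

For $(4,3)$ we have $x=(1,3,3,3)$ and $y=(0,3,3,3)$. So
\[P=1-3\rho+3\rho^2+3\rho^3,\]
which is positive for $\rho\geq 0$ because $1-3\rho+3\rho^2$ has no real root.

For $(6,4)$ we have $x=(1,4,16,40,88,184)$ and $y=(0,0,12,36,84,180)$. So
\[P=1+20\rho(1-\rho+2\rho^2)+230\rho^4+184\rho^5>0.\]

For $(9,5)$, the values for $j\leq6$ are $x=(1,5,25,125,505,1805,6025)$ and $y=(0,0,0,60,360,1500,5400)$. The coefficients for $j=7,8$ are positive, since $x_j\geq y_j$ and $2(8-j)/5<1$. So
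\[P\geq 1+40\rho+700\rho^2+280\rho^3-4970\rho^4+280\rho^5+47740\rho^6.\]
This is positive, because $700\rho^2+47740\rho^6\geq 2\sqrt{700\cdot47740}\,\rho^4\geq 4970\rho^4$.

Finally, suppose $b\leq\sum_{k=2}^q q/k$. Let $J$ be the number of uniform draws needed to see $q-1$ colors, so that $G_j=\bb P(J>j)$. It is a sum of independent geometric variables with means $q/k$ for $2\leq k\leq q$. Hence $\bb E J\geq b$, and the law of $J$ is log-concave. Log-concavity implies that $h_j=1-G_{j+1}/G_j$ is nondecreasing. When $h_j>0$, it follows that
\[b-j\leq \bb E(J-j\mid J>j)=\sum_{i\geq0}\frac{G_{j+i}}{G_j}\leq\sum_{i\geq0}(1-h_j)^i=\frac1{h_j}.\]
So every bracket in \eqref{eq:poly} is nonnegative. The bracket for $j=0$ equals $1$.
\end{proof}

Together with Theorem \ref{thm:limit}, this proves part (1) of Theorem \ref{thm:general}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the lower bounds remain, and they are standard. Let $X$ be an $F_r$-fiid $k$-coloring of $T_{2r}$. The law of $(X_e,X_{s_i})$ is supported off the diagonal, and the product of its marginals gives that set measure at most $1-1/k$. So the mutual information of the pair is at least $-\ln(1-1/k)$, that is,
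\[H(X_e,X_{s_i})\leq 2H(X_e)+\ln(1-1/k).\]
Theorem \ref{thm:entropy} and the bound $H(X_e)\leq\ln k$ now give $k(1-1/k)^r\geq1$. This fails for $(r,k)=(2,2)$ and for $(r,k)=(3,3)$.
\end{proof}

\section{Cutting and repairing}\label{sec:repair}

To color graphs other than $T_d$, we stop the recursion at a finite stage $n$ and repair the errors. We cannot simply avoid all errors with the local lemma. Our bound on their probability is of order $\theta^n$, while each depends on about $b^n$ vertices.

As in Beck's algorithm \cite{Be} and in \cite[Section 3]{Th}, we therefore erase colors around the errors, leaving each erased vertex at least two available colors. This is enough when the erased components are small trees. A long erased path can be cut at any vertex whose side branches are able to adapt to its color. We show that a branch can adapt with probability as close to $1$ as we like, \emph{whatever happens outside it}. The side branches of a path are disjoint, so a path of length $\ell$ with no place to cut has probability at most $\delta^\ell$, with $\delta$ as small as we like. This is strong enough for the local lemma.

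Let $M\geq2$, $K$ and $n$ be integers to be chosen. Consider a $d$-regular graph with arbitrary data, and its stage $n$ configuration.

\begin{dfn}
Let $E$ be the set of vertices that are unsound or have an unsound neighbor. A set $U$ of vertices is \textbf{closed} if $E\subseteq U$ and every rising path that starts in $U$ stays in $U$.

Let $\Down(z)$ be the set of starting points of rising paths that end at $z$, including $z$ itself. Put
\[S=\{z:\ \Down(z)\cap E\neq\emptyset\ \text{ or }\ |\Down(z)|\geq K\}.\]
\end{dfn}

If $z\sim z'$ and $t(z)\leq t(z')$, then $\Down(z)\subseteq\Down(z')$. So $S$ is closed. The set $\Down(z)$ is connected, so whether $z\in S$ is determined by the data within a bounded distance of $z$.

\begin{lem}\label{lem:lists}
If $U$ is closed, then $c$ is proper outside $U$, and for each $v\in U$ at least two colors are not used by $c$ on the neighbors of $v$ outside $U$.
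\end{lem}
\begin{proof}
Vertices outside $U$ are sound, so the first claim follows from Lemma \ref{lem:sound}(1). If $v\in U$ has a neighbor outside $U$, then $v$ is sound. Every such neighbor $w$ has $t(w)<t(v)$, so Lemma \ref{lem:sound}(3) applies.
\end{proof}

\begin{dfn}
An ordered pair of neighbors $(x,y)$ is \textbf{clean} if
\begin{enumerate}
\item[(C1)] no rising path with $M$ edges starts at $y$ and avoids $x$, and
\item[(C2)] no vertex of $\br_x(y)$ with depth in $(M,3M]$ belongs to $S$.
\end{enumerate}
\end{dfn}

\begin{lem}[Branch Lemma]\label{lem:branch}
For every $\epsilon>0$ there are $M,K,n$ with the following property. For any neighbors $x,y$ in $T_d$, there is an event of probability greater than $1-\epsilon$, depending only on the data in $\br_x(y)$, on which $(x,y)$ is clean for every choice of the remaining data.
\end{lem}
\begin{proof}
By symmetry we may fix $x$ and $y$. Depths refer to $\br_x(y)$, and any vertex said to have a depth lies in this branch. Take random data on all of $T_d$, with limit configuration $m_\infty$. Choose $D\geq1$, then $M>D+1$, then $K$, and then $n\geq R:=3M+K$, so that each of the following fails with probability less than $\epsilon/4$.
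\begin{enumerate}
\item[(a)] In $m_\infty$, no path $x,y,v_2,\dots,v_{D+1}$ has an open sequence of sites.
\item[(b)] In $m_\infty$, no rising path leads from depth $D+1$ to depth $M+1$.
\item[(c)] In $m_\infty$, every $z$ of depth at most $3M$ has $|\Down(z)|<K$.
\item[(d)] For all $j\geq n-R$, we have $m_j=m_\infty$ on every edge of the branch that points toward $x$ from depth at most $R+1$.
\end{enumerate}
This is possible for (a) because the failure probability is at most $C\theta^D$, by the Path Lemma. It is possible for (b), (c) and (d) by Theorem \ref{thm:limit}.

Suppose that (a)--(d) and the conclusions of Theorem \ref{thm:limit} hold. Change the data outside the branch in any way, and let $m'_j$ be the resulting configurations. We will show that $(x,y)$ is clean in $m'_n$. This proves the lemma: by Fubini's theorem, for some fixed value of the outside data, the branch data for which our assumptions hold have probability greater than $1-\epsilon$.

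First we claim that $m_n'=m_\infty$ on every directed edge whose ends both have depth in $[D,R+1]$. Messages pointing toward $x$ depend only on the data in the branch, so for these the claim follows from (d). For the other direction, take a path $x,v_1,\dots,v_{k+1}$ with $v_1=y$ and $D\leq k\leq R$. Let $\zeta_1,\dots,\zeta_k$ be the sites along it in $m_\infty$. Unwinding the recursion and using (d), we see that $m'_n(v_k\to v_{k+1})$ is the result of feeding $m'_{n-k}(x\to y)$ through these sites. Also, $m_\infty(v_k\to v_{k+1})$ is the result of feeding $m_\infty(x\to y)$ through them. By (a) and Lemma \ref{lem:feed}, the two runs agree after $D$ sites, and hence after $k$. This proves the claim.

So in $m'_n$, every vertex with depth in $[D+1,R]$ is sound and has the same time as in $m_\infty$. In particular, (b) also holds in $m'_n$. Now take a path that starts outside the branch or at depth at most $D+1$, and ends at depth greater than $M$. It contains a segment leading from depth $D+1$ to depth $M+1$, so it is not rising in either configuration. This gives (C1).

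Finally, let $z$ have depth in $(M,3M]$, and consider $\Down(z)$ in $m_\infty$. By the previous paragraph and (c), all its vertices have depth in $[D+2,R-1]$. So these vertices and their neighbors are sound in $m_n'$ and have the same times in both configurations. It follows that $\Down(z)$ is the same set in $m'_n$, where it misses $E$ and has fewer than $K$ elements. Thus $z\notin S$, which gives (C2).
\end{proof}

Given $M,K,n$, take any $\ell\geq3M$ so large that the data within distance $\ell$ of a vertex determine $t$, $c$ and $S$ within distance $3M$ of it. The same data then determine which pairs starting at that vertex are clean. From now on $G$ is a $d$-regular graph of girth greater than $10\ell$.

\begin{dfn}
A path is \textbf{stuck} if each inner vertex $x$ has a neighbor $y$ off the path such that $(x,y)$ is not clean. Let $\Bad(v)$ be the event that at least one of the following happens:
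\begin{itemize}
\item a stuck path with $\ell$ inner vertices starts at $v$;
\item a path with $\ell$ edges and increasing priorities starts at $v$;
\item some other vertex within distance $2\ell$ of $v$ has the same priority as $v$.
\end{itemize}
\end{dfn}

This event depends only on the data within distance $2\ell$ of $v$.

\begin{lem}\label{lem:bad}
For every $\delta>0$ there are $M,K,n$ such that the following holds for all large $\ell$. There is a finite list $Q$ of data values such that, if the vertices of $G$ choose their data from $Q$ uniformly and independently, then $\bb P(\Bad(v))\leq\delta^\ell$.
\end{lem}
\begin{proof}
By the girth assumption we may compute in $T_d$. Apply the Branch Lemma with $\epsilon=\delta/(2d^2)$, and first use random data. Fix a path with $\ell$ inner vertices, and choose a neighbor off the path for each inner vertex. The resulting $\ell$ branches are disjoint, so the probability that none of the $\ell$ pairs is clean is at most $\epsilon^\ell$. Summing over paths and choices gives, for large $\ell$,
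\[\bb P(\Bad(v))\leq d^{\ell+1}(d\epsilon)^\ell+\frac{d^\ell}{(\ell+1)!}\leq\frac{\delta^\ell}2.\]

Now let $Q$ be a long list of independent samples of the random data at a vertex, and let each vertex pick an entry uniformly. Given that the vertices within distance $2\ell$ of $v$ pick different entries, their data are distributed exactly as random data. If $Q$ is long enough, a repeated entry has probability at most $\delta^\ell/2$. So the bound holds on average over $Q$, and hence for some $Q$.
\end{proof}

The next lemma is deterministic.

\begin{lem}[Repair Lemma]\label{lem:repair}
There is an isomorphism-invariant rule of radius $10\ell$ that turns any data on $G$ into a partial $q$-coloring. A vertex $v$ is colored unless $\Bad(w)$ occurs for some $w$ within distance $10\ell$ of $v$.
\end{lem}
\begin{proof}
Call $x$ a \textbf{cut vertex} if it is the midpoint of a path in $S$ with $2M+3$ vertices, and $(x,y)$ is clean for every neighbor $y$ off this path. By (C2), the two neighbors on the path do not give clean pairs. For a cut vertex $x$ and a clean pair $(x,y)$, the \textbf{zone} $Z(x,y)$ is the part of $\br_x(y)$ of depth at most $M$. We record three facts.

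\emph{(i) If $Z(x,y)$ is a zone, then $\br_x(y)$ has no cut vertex of depth at most $3M$.} By (C2), such a vertex would have depth at most $M$. One half of its path in $S$ leads away from $x$, and so passes through depth $M+1$. This contradicts (C2).

\emph{(ii) Distinct zones are disjoint and nonadjacent.} This is clear for two zones at the same cut vertex. Suppose that $Z(x,y)$ and $Z(x',y')$ meet or are adjacent, with $x\neq x'$. Then $x$ and $x'$ are within distance $2M+1\leq3M$, and both zones lie in a ball that is a tree. By (i), $x'\notin\br_x(y)$ and $x\notin\br_{x'}(y')$. So the path in this tree from one zone to the other passes through both $x$ and $x'$, a contradiction.

\emph{(iii) A path in $S$ with $2\ell$ vertices and no cut vertex contains a stuck path with $\ell$ inner vertices.} Since $2\ell\geq\ell+2M+2$, the path has $\ell$ consecutive vertices with at least $M+1$ further vertices on each side. None of them is a cut vertex, so each has a neighbor off the path giving a pair that is not clean.

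For each zone $Z(x,y)$, let $W(x,y)$ be the set of endpoints of rising paths that start at $y$ and avoid $x$. It contains $y$, and it lies in $Z(x,y)$ by (C1). Let $U$ be the union of $S$ and all the sets $W(x,y)$. A rising step from $W(x,y)$ either stays in $W(x,y)$ or goes to $x\in S$, so $U$ is closed.

Keep the coloring $c$ outside $U$. By Lemma \ref{lem:lists}, each vertex of $U$ has a list of at least two colors that do not conflict with the colors we kept. The only edge within $U$ that leaves a zone $Z(x,y)$ is $xy$. Indeed, the other vertices adjacent to the zone have depth $M+1$, so they are outside $S$ by (C2) and outside all zones by (ii).

By (i), the set $U$ is partitioned into the cut vertices, the vertices of $U$ that lie in zones, and a remaining set $U_1\subseteq S$. We color these in three steps, always taking the least permitted color.
\begin{enumerate}
\item Take each component of $U_1$ that has distinct priorities and no path with $2\ell$ vertices. By the girth assumption it is a finite tree. Color it from the lists, working outward from its vertex of least priority. Each vertex has to avoid only the color of its parent.
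\item Repeat the following $\ell$ times. Color each uncolored cut vertex whose neighbors in $U_1$ are all colored, and whose priority is smaller than that of every uncolored adjacent cut vertex. All but two neighbors of a cut vertex lie in the sets $W(x,y)$ and are still uncolored. As $q\geq3$, a color is available.
\item Take each zone $Z(x,y)$ for which $x$ has been colored. Color each component of $U\cap Z(x,y)$ from the lists, working outward from its vertex nearest to $x$. Again each vertex has to avoid at most one new color.
\end{enumerate}
The result is a partial coloring. The partition and the lists are determined within radius $2\ell$. The three steps add at most $2\ell+1$, $\ell+1$ and $M+1$ to this radius, so the total is less than $10\ell$.

Suppose that $v\in U_1$ and no bad event occurs within distance $5\ell$ of $v$. By (iii), no path in $U_1$ with $2\ell$ vertices starts within distance $2\ell$ of $v$. So the component of $v$ contains no such path at all, and it has diameter less than $2\ell$. Its priorities are therefore distinct, and $v$ is colored in step (1).

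Next let $v$ be a cut vertex with no bad event within distance $7\ell$. Then all vertices of $U_1$ within distance $\ell+1$ of $v$ are colored, and nearby adjacent vertices have distinct priorities. If $v$ were uncolored after step (2), tracing back through the $\ell$ repetitions would give a path from $v$ with $\ell$ edges and decreasing priorities. Its reverse would witness a bad event. So $v$ is colored.

Finally, a vertex of $U\cap Z(x,y)$ is within distance $M$ of $x$, and it is colored whenever $x$ is.
\end{proof}

We can now finish the proof of the general theorem.

\begin{proof}[Proof of Theorem \ref{thm:general}, parts (2)--(4)]
Given a graph of maximum degree at most $d$, attach $d-\deg(v)$ infinite rooted $b$-ary trees to each vertex $v$. The result is a $d$-regular graph $G$ with no new cycles, and it is Borel if the original graph is. It suffices to color $G$.

Apply Lemma \ref{lem:bad} with $\delta=d^{-40}$, fix a large $\ell\geq3$, and put $g_0=10\ell+1$. Consider the constraints on functions $V(G)\to Q$ which say that no event $\Bad(v)$ occurs. Each is violated with probability at most $p=d^{-40\ell}$. The events at $v$ and $w$ share vertices only if $v$ and $w$ are within distance $4\ell$, so $\Delta+1\leq d^{4\ell+1}$. Thus
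\[p(\Delta+1)^8\leq d^{8-8\ell}\leq2^{-15}.\]
By the ordinary Lov\'asz local lemma and compactness, some choice of data avoids all the bad events. The Repair Lemma turns it into a $q$-coloring of $G$. This proves (2).

For (3), choose a Borel probability measure $\mu'$ on $V(G)$ with $\mu\ll\mu'$, such that the union of the components meeting any $\mu'$-null set is $\mu'$-null. Such a measure exists for every locally countable Borel graph, by the Feldman--Moore theorem. Theorem \ref{thm:lll} gives $\mu'$-measurable data avoiding the bad events. Outside a null union of components these data are Borel, and therefore so is the coloring given by the Repair Lemma. Color the remaining components using (2). The result is $\mu$-measurable.

For (4), let $n$ now denote the number of vertices of the forest. Each vertex simulates the trees attached to it. Given $\eta>0$, choose $\delta$ so that $(d^{10}\delta)^\eta\leq e^{-3}$, and take $\ell=\lceil\eta\ln n\rceil$. For large $n$, choose data as in Lemma \ref{lem:bad} and run the rule of the Repair Lemma, which takes $10\ell$ rounds. Some vertex of the forest is left uncolored with probability at most
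\[n\,d^{10\ell+1}\delta^\ell\leq d\,n^{-2}\leq 1/n.\]
Since $\eta$ was arbitrary, $o(\log n)$ rounds suffice.
\end{proof}

\section{Some open questions}

Three colors suffice for $d\leq4$, and the entropy bound rules them out for $d\geq6$. One degree is left.

\begin{prb}
Does $T_5$ have an fiid $3$-coloring? Is every graph of maximum degree $5$ and large enough girth $3$-colorable?
\end{prb}

Our process does not decide this. For $(d,q)=(5,3)$, the polynomial in Proposition \ref{prop:comp} is $1-12\rho-6\rho^2+4\rho^3+3\rho^4$, which is negative at $\rho=1$. So this pair is not subcritical.

The first free group whose measurable chromatic number we do not determine is $F_4$. The entropy bound and the pair $(9,5)$ leave two possible values.

\begin{prb}
Is the measurable chromatic number of the Bernoulli shift of $F_4$ equal to $4$ or to $5$?
\end{prb}

Lastly, we have made no attempt to estimate $g_0$, and the value coming from the proof is presumably far from the truth.

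\begin{prb}
What is the largest girth of a $4$-regular $4$-chromatic graph?
\end{prb}

\end{document}
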